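\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\PP{\mathbb P}
\def\V{\mathcal V}
\def\W{\mathcal W}
\def\F{\mathcal F}
\def\Sc{\mathcal S}
\def\Id{\mathrm{Id}}
\def\e{\varepsilon}
\def\CH{C^{1+\text{H\"older}}}

\begin{document}

\title[Lyapunov spectrum rigidity for irreducible automorphisms]
{Lyapunov spectrum rigidity for irreducible toral automorphisms holds locally but not globally}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an irreducible Anosov automorphism of a torus. We prove that a volume-preserving $C^1$-small perturbation of $L$ with the same Lyapunov exponents is smoothly conjugate to $L$. No condition is placed on the multiplicities of the exponents or on the powers of $L$. Both remaining hypotheses are needed: the conclusion fails for every reducible $L$, and it fails for some Anosov diffeomorphisms of $\T^3$ that are not close to their linear part. We also prove local rigidity for all totally irreducible automorphisms with two-dimensional center.
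\end{abstract}

\maketitle

\section{Introduction and statements of results}

A matrix $L\in GL(d,\Z)$ without eigenvalues on the unit circle defines an Anosov automorphism of $\T^d=\R^d/\Z^d$. By structural stability, for each diffeomorphism $f$ that is $C^1$ close to $L$ there is a homeomorphism $h$, homotopic to the identity, with
$$
h\circ L=f\circ h .
$$
Typically $h$ is not differentiable, and the rigidity problem asks which invariants of $f$ detect its smoothness. The answer depends on whether $L$ is \emph{irreducible}, meaning that its characteristic polynomial does not factor over $\Q$.

The classical invariants are the periodic data, that is, the conjugacy classes of $D_pf^n$ at the points $p=f^np$. Following work that includes \cite{dlL,G,GKS11,DG,KS26}, Wang \cite{W} recently proved that an Anosov diffeomorphism with the same periodic data as its irreducible linear part is $\CH$ conjugate to it. For $C^2$ diffeomorphisms her theorem is global: $f$ need not be close to $L$.

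The Lyapunov exponents of an invariant volume are a much coarser invariant, consisting of only $d$ numbers. Saghin and Yang \cite{SY} discovered that they nevertheless detect smoothness near an irreducible $L$ whose eigenvalues have distinct moduli; see \cite{D} for nilmanifolds. Gogolev, Kalinin and Sadovskaya then allowed double exponents.

\vskip.2cm
\noindent\cite[Theorem 1.1]{GKS18} {\it Suppose that $L$ is Anosov, $L^4$ is irreducible, and at most two eigenvalues of $L$ share any given modulus. Then a volume-preserving $C^2$ diffeomorphism that is $C^1$ close to $L$ and has the Lyapunov exponents of $L$ is $\CH$ conjugate to $L$.}
\vskip.2cm

Kalinin, Sadovskaya and Wang \cite{KSW} later showed that this conjugacy is $C^\infty$ when $f$ is. To our knowledge, the assumptions on $L$ have not been weakened since. Our main theorem covers all irreducible $L$. Throughout, a \emph{volume} is a probability measure with positive continuous density, and exponents are counted with multiplicity.

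\begin{theorem}\label{main}
Let $L$ be an irreducible Anosov automorphism of $\T^d$ and let $0<\alpha<1$. There is a $C^1$ neighborhood $\mathcal U$ of $L$ with the following property. If a $C^{1+\alpha}$ diffeomorphism $f\in\mathcal U$ preserves a volume whose Lyapunov exponents are those of $L$, then $f$ is $\CH$ conjugate to $L$. If $f$ is $C^\infty$, then so is the conjugacy.
\end{theorem}

The companion matrices of $t^4+3t^2+1$ and $t^6-3t^3+1$ are simple examples not covered by \cite{GKS18}.

\begin{remark}\label{mme}
The volume enters the proof only through the fact that it has maximal entropy. Thus the theorem holds without volume preservation if the exponents are taken with respect to the measure of maximal entropy. By periodic approximation of exponents \cite[Theorem 1.4]{K}, it is then enough that the eigenvalues of $D_pf^n$ and $L^n$ have the same moduli whenever $p=f^np$. This strengthens the local theorem of \cite{W}, where these matrices are assumed conjugate.
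\end{remark}

In view of \cite{W}, one would hope to drop the closeness to $L$ from Theorem~\ref{main}. This is impossible, and irreducibility cannot be relaxed either.

\begin{theorem}\label{sharp} $\;$
\begin{itemize}
\item[(a)] Every reducible Anosov automorphism $L$ is a $C^\infty$ limit of volume-preserving diffeomorphisms that have the Lyapunov exponents of $L$ and are not $C^1$ conjugate to $L$.
\item[(b)] There exist an irreducible Anosov automorphism $L$ of $\T^3$ with three distinct positive eigenvalues and a real-analytic volume-preserving Anosov diffeomorphism $f$ homotopic to $L$, such that $f$ has the Lyapunov exponents of $L$ and is not $C^1$ conjugate to $L$.
\end{itemize}
\end{theorem}

Hence \emph{an Anosov automorphism of a torus has locally rigid Lyapunov spectrum if and only if it is irreducible}. Part (a) is a version of the examples of de la Llave \cite{dlL} and Gogolev \cite{G}, included to complete this equivalence. Part (b) builds on the work of Carrasco and Saghin \cite{CS}, who showed that strong shears can push the top exponent above that of the linear part and who discussed continuity of exponents under such deformations. We construct an explicit family of this kind and apply the intermediate value theorem.

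\vskip.2cm
Our argument also works in the presence of a center direction. An automorphism is \emph{totally irreducible} if all its positive powers are irreducible. The next result was obtained in \cite{GKS18,KSW} under the extra assumption that the eigenvalues off the unit circle are real.

\begin{theorem}\label{partial}
Let $L$ be a totally irreducible automorphism of $\T^d$ with exactly two eigenvalues on the unit circle. Let $f$ be a volume-preserving diffeomorphism sufficiently close to $L$, in the $C^5$ topology if $d>4$ and in the $C^{22}$ topology if $d=4$. If the volume has the Lyapunov exponents of $L$, then $f$ is $\CH$ conjugate to $L$. If $f$ is $C^\infty$, then so is the conjugacy.
\end{theorem}

\section{Notation, preliminaries, and outline of the proof of Theorem \ref{main}}

\subsection{Notation and preliminaries}\label{setting}
Sections 2--4 use the following setting, which serves both Theorem \ref{main} and Theorem \ref{partial}. The automorphism $L$ is irreducible and has nontrivial stable and unstable subspaces $E^s$ and $E^u$; eigenvalues of modulus one are allowed. The $C^{1+\alpha}$ diffeomorphism $f$ is $C^1$ close to $L$, and $h\circ L=f\circ h$ for a homeomorphism $h$ homotopic to the identity. We lift $h$ to $\R^d$ and use $hLh^{-1}$ as the lift of $f$. Then $h-\Id$ and $f-L$ are $\Z^d$-periodic. We identify periodic functions with functions on $\T^d$, and write $m$ for the Lebesgue measure on $\T^d$.

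The closure in $\T^d$ of an $L$-invariant subspace is an invariant subtorus. So, by irreducibility, \emph{every nonzero $L$-invariant subspace is dense in $\T^d$, and its action by translations is ergodic}.

Since $L$ is diagonalizable over $\C$, we can split $\R^d$ into invariant blocks according to the moduli of the eigenvalues, and choose an inner product for which the blocks are orthogonal and $L$ is a similarity on each. Let $V_1,\dots,V_\ell$ be the unstable blocks, with moduli $1<\rho_1<\dots<\rho_\ell$, and put $U_i=V_i\oplus\dots\oplus V_\ell$. The splitting persists as a $Df$-invariant splitting into nearby bundles. These are $\beta$-H\"older, where $\beta\in(0,\alpha]$ depends only on $L$ and $\alpha$ \cite{HPS,Pes}. We write $E_i^f$ for the bundle close to $V_i$.

Fix $\lambda>0$ that is not the modulus of an eigenvalue, and let $\R^d=E^{<\lambda}\oplus E^{>\lambda}$ be the corresponding splitting for $L$. By the Hadamard--Perron theorem \cite[Theorem 6.2.8]{KH}, for $f$ close to $L$ the sets
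\begin{align*}
W^{<\lambda}(p)&=\{q\in\R^d:\ \sup\nolimits_{n\ge0}\lambda^{-n}|f^nq-f^np|<\infty\},\\
W^{>\lambda}(p)&=\{q\in\R^d:\ \sup\nolimits_{n\ge0}\lambda^{n}|f^{-n}q-f^{-n}p|<\infty\}
\end{align*}
are $C^1$ graphs with small Lipschitz constants over $E^{<\lambda}$ and $E^{>\lambda}$, tangent to the corresponding sums of invariant bundles. Choose $1<\lambda_0<\rho_1<\lambda_1<\dots<\rho_\ell<\lambda_\ell$ and set
$$
\W_i(p)=W^{>\lambda_{i-1}}(p),\qquad \V_i(p)=\W_i(p)\cap W^{<\lambda_i}(p).
$$
Then $\V_i(p)$ is a $C^1$ graph over $V_i$ with small Lipschitz constant, tangent to $E^f_i$. As $h-\Id$ is bounded and $\lambda_i>1$, we have
\begin{equation}\label{weak}
h(x+E^{<\lambda_i})=W^{<\lambda_i}(hx).
\end{equation}
Uniform continuity of $h^{-1}$ shows that $h^{-1}(\W_1(hx))\subset x+E^u$. This subset is closed, and it is open by invariance of domain. Therefore
\begin{equation}\label{unstable}
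h(x+U_1)=\W_1(hx),
\end{equation}
and likewise $h(x+E^s)$ is the stable leaf of $hx$. Hence there is $\nu<1$, depending only on $L$, such that for $n\ge0$
\begin{equation}\label{nu}
\begin{aligned}
|h(L^ny)-h(L^nx)|&\le\nu^n|hy-hx| &&\text{if } y-x\in E^s,\\
|h(L^{-n}y)-h(L^{-n}x)|&\le\nu^n|hy-hx| &&\text{if } y-x\in E^u.
\end{aligned}
\end{equation}

We call $h$ \emph{regular along $V_i$} if its derivative along $V_i$ exists at every $x$, is an isomorphism $V_i\to E_i^f(hx)$, is continuous on $\T^d$, and is uniformly $\beta$-H\"older on the planes $x+V_i$.

\subsection{Outline of the proof of Theorem \ref{main}}\label{outline}
We use the induction over blocks from \cite{G,GKS11}. It rests on two propositions, of which the first is the new one.

\begin{proposition}\label{block}
Suppose that $h(x+V_i)=\V_i(hx)$ for all $x$, and that all Lyapunov exponents of $Df|_{E_i^f}$ with respect to $h_*m$ equal $\log\rho_i$. Then $h$ is regular along $V_i$.
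\end{proposition}

\begin{proposition}[cf.\ Proposition 2.4 in \cite{GKS11}]\label{fast}
Suppose that $i<\ell$, that $h(x+U_i)=\W_i(hx)$ for all $x$, and that $h$ is regular along $V_i$. Then $h(x+U_{i+1})=\W_{i+1}(hx)$ for all $x$.
\end{proposition}

They imply Theorem \ref{main} as follows. Let $\mu$ be the invariant volume. By Pesin's formula its entropy is the sum of the positive exponents of $L$, which is the topological entropy of $L$. Since $m$ is the only measure of maximal entropy for $L$ \cite{B}, we get $\mu=h_*m$. The exponents on $E_i^f$ are close to $\log\rho_i$, and so they equal $\log\rho_i$.

If $h(x+U_i)=\W_i(hx)$ for all $x$, then intersecting with \eqref{weak} gives $h(x+V_i)=\V_i(hx)$. Starting from \eqref{unstable} and alternating the two propositions, we find that $h$ is regular along every unstable block. The stable blocks are treated by passing to the inverses. We now use the following fact.

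\begin{lemma}[a special case of \cite{J}, iterated]\label{journe}
If $\R^d$ is a direct sum of subspaces and a continuous function on $\T^d$ is uniformly $C^{1+\beta}$ along each of them, $0<\beta<1$, then it is $C^{1+\beta}$.
\end{lemma}

So $h$ is $C^{1+\beta}$. Its derivative maps each block onto the corresponding bundle, and hence $h$ is a diffeomorphism. Finally, by \cite[Theorem 1.1]{KSW}, a $\CH$ conjugacy between a $C^\infty$ diffeomorphism and an irreducible hyperbolic or partially hyperbolic automorphism is $C^\infty$. This proves Theorem \ref{main} and Remark \ref{mme}, given the propositions.

\vskip.1cm
In \cite{GKS18}, the analog of Proposition \ref{block} is proved by excluding invariant sub-bundles of $E_i^f$, which is where the assumptions on $L$ are needed. We make use of such sub-bundles instead. In linearizing coordinates on the leaves of $\V_i$, the conjugacy becomes a family of homeomorphisms $P_x$ of $V_i$. The invariance principle yields a nonzero subspace on which all $P_x$ are linear, and irreducibility then forces them to be linear on $V_i$. Passing from a conformal sub-bundle to the whole block is also the plan of \cite{W}, where it is carried out using periodic data and Fourier analysis.

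\section{Proof of Proposition \ref{block}}

We drop the index and write $V$, $\V$, $E^f$, $\rho$. Fix $\e>0$ with
$$
e^{2\e}\nu^\beta<1\quad\text{and}\quad e^{2\e}<\rho .
$$

\subsection{Linearizing coordinates}
Let $\pi:\R^d\to V$ be the orthogonal projection and let $\iota(p)=(\pi|_{E^f(p)})^{-1}$. The function $\bar A(p)=\pi\circ D_pf\circ\iota(p)\in GL(V)$ is $\beta$-H\"older and close to $L|_V$. Put $A_x=\bar A(hx)$ and $A^n_x=A_{L^{n-1}x}\cdots A_x$. We take the neighborhood of $L$ so small that
\begin{equation}\label{bunch}
\|A_x\|\le\rho e^{\e},\qquad \|A_x^{-1}\|\le\rho^{-1}e^{\e}<1 .
\end{equation}
The cocycle $A$ over $(L,m)$ has the single exponent $\log\rho$.

If linear maps $B_j,B'_j$ obey the bounds \eqref{bunch}, then the products $Q_n=(B'_{n-1}\cdots B'_0)^{-1}B_{n-1}\cdots B_0$ satisfy
\begin{equation}\label{tele}
\|Q_{n+1}-Q_n\|\le e^{2\e n}\|B_n-B'_n\| .
\end{equation}
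This estimate, its analog for inverses, and \eqref{nu} give the usual \emph{holonomies}
$$
H_{x,y}=\begin{cases}
\lim_{n\to\infty}(A^n_y)^{-1}A^n_x, & y-x\in E^s,\\[2pt]
\lim_{n\to\infty}A^n_{L^{-n}y}(A^n_{L^{-n}x})^{-1}, & y-x\in E^u .
\end{cases}
$$
The limits are uniform for bounded $y-x$, so they are continuous. For points of one stable or one unstable plane,
\begin{equation}\label{hol}
\begin{gathered}
H_{y,z}H_{x,y}=H_{x,z},\qquad H_{Lx,Ly}A_x=A_yH_{x,y},\\
\|H_{x,y}-\Id\|\le C|hx-hy|^\beta .
\end{gathered}
\end{equation}

Since $h(x+V)=\V(hx)$ is a graph over $V$, the formula
$$
g_x(v)=\pi\big(h(x+v)-h(x)\big)
$$
defines a homeomorphism of $V$, at uniformly bounded distance from the identity. The map $z\mapsto h(x+g_x^{-1}z)$ is the graph parametrization of $\V(hx)$, and its derivative is $\iota$. In these coordinates $f^n$ becomes the diffeomorphism $f^n_x=g_{L^nx}\circ L^n\circ g_x^{-1}$ of $V$, and
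$$
Df^n_x(g_xv)=A^n_{x+v}.
$$
In particular, $z\mapsto Df^1_x(z)$ is $\beta$-H\"older and $(f^1_x)^{-1}$ is a contraction, both uniformly in $x$.

The next lemma combines non-stationary linearization \cite{GK,S,KS06} with smoothness of stable holonomy under bunching. Both are well known, and we prove the exact form that we need.

\begin{lemma}\label{coord}
There are $C^1$ diffeomorphisms $\Phi_x$ of $V$ with $\Phi_x(0)=0$ and $D\Phi_x(0)=\Id$ such that the maps $P_x=\Phi_x\circ g_x$ have the following properties. The map $(x,v)\mapsto(x,P_xv)$ is a homeomorphism of $\T^d\times V$, and
\begin{align}
P_{Lx}(Lv)&=A_xP_x(v),\label{P1}\\
P_x(v+w)&=P_x(v)+H_{x+v,x}P_{x+v}(w).\label{P2}
\end{align}
For $s\in E^s$, the map $G_{x,s}=P_{x+s}\circ P_x^{-1}$ is a $C^1$ diffeomorphism with
\begin{equation}\label{P3}
DG_{x,s}(P_xv)=H_{x+s+v,\,x+s}\,H_{x+v,\,x+s+v}\,H_{x,\,x+v}.
\end{equation}
\end{lemma}

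\begin{proof}
The maps $A^n_{L^{-n}x}\circ(f^n_{L^{-n}x})^{-1}$ fix $0$, and their derivatives at $g_xv$ are $A^n_{L^{-n}x}(A^n_{L^{-n}(x+v)})^{-1}$. So they converge in $C^1$ on bounded sets, uniformly in $x$, to maps $\Phi_x$ with
$$
D\Phi_x(g_xv)=H_{x+v,x},\qquad
\Phi_x=A^n_{L^{-n}x}\circ\Phi_{L^{-n}x}\circ(f^n_{L^{-n}x})^{-1}.
$$
By the first identity, each $\Phi_x$ is a local diffeomorphism, is injective on a fixed ball around $0$, and has image containing a fixed ball around $0$. The second identity then shows that $\Phi_x$ is bijective, and it also gives \eqref{P1}. Thus $(x,v)\mapsto(x,P_xv)$ is a continuous bijection, and it is a homeomorphism by invariance of domain.

We have $g_x(v+w)=g_x(v)+z$, where $z=g_{x+v}(w)$. As functions of $z$, both sides of \eqref{P2} have derivative $H_{x+v+w,x}$, and they agree at $z=0$. This proves \eqref{P2}.

For \eqref{P3}, put $y=x+s$. It suffices to show that $\gamma=g_y\circ g_x^{-1}$ is $C^1$ with derivative $H_{x+v,y+v}$ at $z=g_xv$. Let $\gamma_n=(f^n_y)^{-1}\circ f^n_x$. By \eqref{nu}, the points
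$$
f^n_y(\gamma z)=g_{L^ny}(L^nv)\quad\text{and}\quad f^n_y(\gamma_nz)=g_{L^nx}(L^nv)
$$
are within $C\nu^n$ of each other, with $C$ independent of $z$ and $n$. The inverse maps contract, so $|f^j_y(\gamma z)-f^j_y(\gamma_nz)|\le C\nu^n$ for $0\le j\le n$. In particular $\gamma_n\to\gamma$ uniformly. Next,
$$
D\gamma_n(z)=\big[Df^n_y(\gamma_nz)^{-1}Df^n_y(\gamma z)\big]\,(A^n_{y+v})^{-1}A^n_{x+v},
$$
and by \eqref{tele} the bracket is $\Id+O(ne^{2\e n}\nu^{\beta n})$. Hence $D\gamma_n(z)\to H_{x+v,y+v}$ uniformly, as required.
\end{proof}

Our goal is to show that every $P_x$ is linear.

\subsection{An invariant subspace}\label{subspace}
The projectivization of $A$ is a homeomorphism of $\T^d\times\PP V$. It has an invariant probability measure projecting to $m$. Let $\eta_x$ be its conditional measures on $\PP V$, so that $(A_x)_*\eta_x=\eta_{Lx}$ almost everywhere. We apply the invariance principle of Ledrappier \cite{Le} and Avila--Viana \cite{AV} in its measurable form, which does not require accessibility.

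\begin{lemma}[Invariance principle, see \cite{ASV}]\label{IP}
Consider a continuous linear cocycle with continuous stable and unstable holonomies over a hyperbolic or partially hyperbolic diffeomorphism. Suppose that it has a single Lyapunov exponent with respect to an invariant probability measure $m$. Then for any invariant probability measure of the projectivized cocycle that projects to $m$, there is a set of full $m$-measure on which the conditional measures are invariant under both holonomies.
\end{lemma}

Thus for each $w\in E^s\cup E^u$ we have $(H_{x,x+w})_*\eta_x=\eta_{x+w}$ for a.e.\ $x$. Apply this to the three factors in \eqref{P3}, with $v$ in a countable dense subset of $V$, and use continuity of $DG_{x,s}$. For each $s\in E^s$ and a.e.\ $x$ we obtain
\begin{equation}\label{eta}
DG_{x,s}(z)_*\,\eta_x=\eta_{x+s}\quad\text{for \emph{all} } z\in V.
\end{equation}

Let $k$ be the least dimension of a subspace $F\subset V$ with $\eta_x(\PP F)>0$; possibly $k=\dim V$. By ergodicity, $k$ is a.e.\ constant. Distinct $k$-dimensional subspaces intersect in $\eta_x$-null sets, so those of maximal mass form a finite nonempty family $\F_x$. It depends measurably on $x$, and any linear isomorphism taking $\eta_x$ to $\eta_y$ takes $\F_x$ to $\F_y$. Such families are the first step of amenable reduction, cf.\ \cite{KS13}.

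\begin{lemma}\label{S}
There is a $k$-dimensional subspace $S\subset V$, invariant under a power of $L$, with the following properties. The sets $F_x=P_x(S)$ are subspaces depending continuously on $x$, they are invariant under $H_{x,x+w}$ for all $w\in V\cup E^s$, and $F_x\in\F_x$ for a.e.\ $x$.
\end{lemma}

\begin{proof}
Suppose \eqref{eta} holds and $F\in\F_x$. The continuous map $z\mapsto DG_{x,s}(z)F$ takes values in the finite set $\F_{x+s}$, so it has a constant value $F'$. Since $G_{x,s}(0)=0$, it follows that $G_{x,s}(F)\subset F'$, and the same argument for the inverse gives equality. Hence the families
$$
\Sc_x=\{P_x^{-1}(F):F\in\F_x\}
$$
satisfy $\Sc_{x+s}=\Sc_x$ a.e., for each $s\in E^s$. The map $x\mapsto\Sc_x$ is measurable, with values in the standard Borel space of finite families of closed subsets of $V$. As $E^s$ acts ergodically, $\Sc_x$ is a.e.\ equal to a fixed family $\Sc$. By \eqref{P1}, $L$ permutes the members of $\Sc$.

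Let $S\in\Sc$. Then $P_x(S)$ is a $k$-dimensional subspace for a dense set of $x$. If $x_n\to x$ and subspaces $P_{x_n}(S)$ converge to $F$, then $P_x(S)\subset F$ and $P_x^{-1}(F)\subset S$ by continuity. So $F_x=P_x(S)$ is a subspace for every $x$, and it is continuous in $x$.

For $v\in V$, the holonomy $H_{x,x+v}$ maps the family $P_x(\Sc)$ onto $P_{x+v}(\Sc)$ for a.e.\ $x$, and hence for all $x$. The induced permutation of $\Sc$ is continuous in $v$ and trivial at $v=0$. Thus $H_{x,x+v}F_x=F_{x+v}$. Also $G_{x,s}(F_x)=F_{x+s}$ by definition, and differentiating at $0$ gives $H_{x,x+s}F_x=F_{x+s}$.

Finally, for $v\in S$, \eqref{P2} yields $P_x(v+S)=P_x(v)+F_x=F_x$, that is, $v+S=S$. So $S$ is a closed subgroup of $V$ homeomorphic to $\R^k$, and therefore a $k$-dimensional subspace.
\end{proof}

\subsection{The transition maps are linear on $F_x$}

\begin{lemma}\label{trans}
For all $x,y\in\T^d$, the map $P_y\circ P_x^{-1}:F_x\to F_y$ is linear.
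\end{lemma}

\begin{proof}
This is a closed condition on $(x,y)$, and $E^s$ is dense in $\T^d$. So it suffices to show that, for each $s\in E^s$ and a.e.\ $x$, the map $G=G_{x,s}$ is linear on $F_x$.

\vskip.1cm
\emph{The case $k\ge2$.} The restriction of $\eta_x$ to $\PP F_x$ is nonzero and gives no mass to proper subspaces. By Furstenberg's lemma \cite[Section 3.2]{Z}, its stabilizer in $PGL(F_x)$ is compact, and hence consists of similarities of some inner product. By \eqref{eta}, all derivatives of the $C^1$ diffeomorphism $DG(0)^{-1}\circ G$ of $F_x$ lie in this stabilizer. So this diffeomorphism is conformal. A conformal $C^1$ diffeomorphism of $\R^k$ onto itself is affine. For $k=2$ this is elementary complex analysis, and for $k\ge3$ it is Liouville's theorem, valid in this regularity by \cite{Ge}. Since $G(0)=0$, the map $G|_{F_x}$ is linear.

\vskip.1cm
\emph{The case $k=1$.} This is the only place where the value of the exponent matters. Let $S=\R u$, and choose $T=L^N$ with $Tu=\Lambda u$, where $\Lambda=\rho^N$. Put $u_x=P_x(u)$ and write
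$$
P_x(tu)=p_x(t)\,u_x,\qquad A^N_xu_x=a(x)\,u_{Tx}.
$$
Here $p_x$ is an increasing homeomorphism of $\R$ fixing $0$ and $1$. Equations \eqref{P1} and \eqref{P2} become
\begin{equation}\label{p}
p_{Tx}(\Lambda t)=a(x)p_x(t),\qquad p_x(t+\tau)-p_x(t)=c(x,t)\,p_{x+tu}(\tau),
\end{equation}
where $a$ and $c$ are continuous and positive. Consider
$$
q_n(x)=\Lambda^np_x(\Lambda^{-n})=\frac{\Lambda^n}{a(x)a(Tx)\cdots a(T^{n-1}x)} .
$$
The assumption on the exponent gives $\int\log a\,dm=\log\Lambda$, so $\int\log q_n\,dm=0$. On the other hand, translation invariance of $m$ and \eqref{p} give
\begin{align*}
\int q_n\,dm&=\int\!\!\int_0^1q_n(x+tu)\,dt\,dm\\
&\le C\int\Lambda^n\!\int_0^1\big(p_x(t+\Lambda^{-n})-p_x(t)\big)\,dt\,dm\le C\max_xp_x(2).
\end{align*}
Since $|\log q|\le2q-\log q$, the integrals $\int|\log q_n|\,dm$ are bounded. Monotone functions are differentiable almost everywhere, so by \eqref{p} and Fubini's theorem $q_n$ converges a.e.\ to a finite limit $q$. By Fatou's lemma $\log q$ is integrable, and thus $q>0$ a.e. From $a(x)q_{n+1}(x)=\Lambda q_n(Tx)$ we see that the a.e.\ nonzero measurable section $Z_x=q(x)u_x$ satisfies
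$$
A^N_xZ_x=\Lambda Z_{Tx}.
$$

For $w\in V\cup E^s$, define $b(x,w)$ by $H_{x,x+w}Z_x=b(x,w)Z_{x+w}$. By \eqref{hol}, $b(x,w)=b(T^nx,T^nw)$ a.e., for all $n\in\Z$. Let $n\to+\infty$ or $n\to-\infty$, so that $T^nw\to0$. Translations are continuous in measure, so $b(\,\cdot\,,T^nw)\to1$ in measure. As $T$ preserves $m$, we conclude that $b(\,\cdot\,,w)=1$ a.e. Now \eqref{P3} shows, exactly as for \eqref{eta}, that for a.e.\ $x$ we have $DG(z)Z_x=Z_{x+s}$ for all $z$. So $G$ is linear on $F_x$.
\end{proof}

\subsection{The maps $P_x$ are linear}
Call a subspace $S\subset V$ \emph{admissible} if
\begin{itemize}
\item[(i)] $S$ is invariant under a power of $L$;
\item[(ii)] each $F_x=P_x(S)$ is a subspace, and $H_{x,x+v}F_x=F_{x+v}$ for all $v\in V$;
\item[(iii)] $P_y\circ P_x^{-1}:F_x\to F_y$ is linear for all $x,y$.
\end{itemize}
Lemmas \ref{S} and \ref{trans} provide a nonzero admissible subspace. We will use the next lemma twice. Its first step, viewing translations as elements of a Lie group acting on a leaf, follows an idea from \cite{KSp,GKS19}.

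\begin{lemma}\label{add}
If $S$ is admissible, then every $u\in S$ satisfies
\begin{equation}\label{additive}
P_x(v+u)=P_x(v)+P_x(u)\quad\text{for all }x\in\T^d,\ v\in V.
\end{equation}
\end{lemma}

\begin{proof}
Let $T=L^N$ preserve $S$ and put $B=A^N_0$, so that $P_0\circ T=B\circ P_0$. For $u\in S$, define $\tau_u:F_0\to F_0$ by $\tau_u(z)=P_0(u+P_0^{-1}z)$. By \eqref{P2} and (iii),
$$
\tau_u(z)=P_0(u)+R(u)z,\quad\text{where } R(u)=H_{u,0}\circ P_u\circ P_0^{-1}\in GL(F_0).
$$
Since $\tau_{u+u'}=\tau_u\tau_{u'}$, the map $R$ is a continuous homomorphism. Hence $R(u)=\exp r(u)$ for a linear map $r:S\to\mathrm{End}(F_0)$. The relation $\tau_{Tu}=B\tau_uB^{-1}$ and \eqref{bunch} give
$$
\|r(u)\|=\|B^nr(T^{-n}u)B^{-n}\|\le(e^{2\e}/\rho)^{Nn}\,\|r\|\,|u|\to0 .
$$
So $R\equiv\Id$. This means that $P_0|_S$ is additive, and hence linear. By (iii), all $P_x|_S$ are linear.

For $v\in V$, condition (ii) now lets us define
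$$
M(x,v)=P_x^{-1}\circ H_{x+v,x}\circ P_{x+v}|_S\in GL(S).
$$
This function is continuous, $M(x,0)=\Id$, and $M(Tx,Tv)=TM(x,v)T^{-1}$ by \eqref{hol} and \eqref{P1}. Since $T|_S$ is a similarity,
$$
\|M(x,v)-\Id\|=\|M(T^{-n}x,T^{-n}v)-\Id\|\to0 .
$$
Thus $H_{x+v,x}P_{x+v}(u)=P_x(u)$ for $u\in S$, and \eqref{P2} turns into \eqref{additive}.
\end{proof}

Let $S\ne0$ be admissible, with $L^NS=S$. The set of $u\in V$ satisfying \eqref{additive} is closed under addition, and it is $L$-invariant by \eqref{P1}. So it contains the nonzero $L$-invariant subspace
$$
\hat S=S+LS+\dots+L^{N-1}S .
$$
For $u\in\hat S$, comparing \eqref{additive} with $P_x(u+v)=P_x(u)+H_{x+u,x}P_{x+u}(v)$ gives
\begin{equation}\label{Phol}
P_{x+u}\circ P_x^{-1}=H_{x,x+u}\quad\text{on all of } V.
\end{equation}
By irreducibility, $\hat S$ is dense in $\T^d$. Hence $P_y\circ P_x^{-1}$ is linear on $V$ for all $x$ and $y$. In other words, $V$ itself is admissible. A second application of Lemma \ref{add} shows that every $P_x$ is linear, and so \eqref{Phol} holds for all $u\in V$.

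\subsection{The conjugacy $h$ is regular along $V$}
The map $g_x=\Phi_x^{-1}\circ P_x$ is now $C^1$, with derivative $P_x$ at $0$. So the derivative of $h$ along $V$ at $x$ exists and equals the isomorphism $\iota(hx)P_x:V\to E^f(hx)$. It is continuous on $\T^d$, and in particular $h$ is Lipschitz along $V$. H\"older continuity of $\iota$, together with \eqref{Phol} and \eqref{hol}, then shows that this derivative is uniformly $\beta$-H\"older along $V$. \qed

\section{Proof of Proposition \ref{fast}}

Write $V=V_i$, $U=U_{i+1}$ and $\rho=\rho_i$. By assumption, the set
$$
\Gamma_x=h^{-1}(\W_{i+1}(hx))-x
$$
lies in $V\oplus U$. For $w\in U$, the graphs $\W_{i+1}(hx)$ and $W^{<\lambda_i}(h(x+w))$ meet in exactly one point, which depends continuously on $(x,w)$. By \eqref{weak}, it follows that
$$
\Gamma_x=\{w+\psi_x(w):w\in U\}
$$
for a continuous map $\psi:\T^d\times U\to V$. Since the leaves of $\W_{i+1}$ form an $f$-invariant partition,
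\begin{equation}\label{psi}
\psi_{Lx}(Lw)=L\psi_x(w),\qquad \psi_x(w+w')=\psi_x(w)+\psi_{x+w+\psi_x(w)}(w').
\end{equation}

We claim that $\psi_{x+v}=\psi_x$ for $v\in V$. Fix $w\in U$ and put
$$
y=x+w+\psi_x(w),\qquad v'=v+\psi_{x+v}(w)-\psi_x(w).
$$
Then $hy\in\W_{i+1}(hx)$ and $h(y+v')\in\W_{i+1}(h(x+v))$. Let a subscript $n$ denote the image under $L^{-n}$. As $\lambda_i>\rho$, both $h(y_n)-h(x_n)$ and $h(y_n+v'_n)-h(x_n+v_n)$ are $o(\rho^{-n})$. The derivative $D(x)$ of $h$ along $V$ is uniformly continuous, and $y_n-x_n\to0$. Hence
\begin{align*}
h(x_n+v_n)-h(x_n)&=D(x_n)v_n+o(\rho^{-n}),\\
h(y_n+v'_n)-h(y_n)&=D(x_n)v'_n+o(\rho^{-n}).
\end{align*}
Subtracting, we get $D(x_n)(v_n-v'_n)=o(\rho^{-n})$. But $|v_n-v'_n|=\rho^{-n}|v-v'|$, and the inverses of $D(x)$ are uniformly bounded. So $v=v'$, which proves the claim.

Since $V$ is dense in $\T^d$, the map $\psi_x$ does not depend on $x$. By \eqref{psi} it is then linear and intertwines $L|_U$ with $L|_V$. These have no common eigenvalue, so $\psi=0$ and $\Gamma_x=U$. \qed

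\section{Proof of Theorem \ref{sharp}}

\subsection{Reducible automorphisms}
Among the irreducible factors of the characteristic polynomial of $L$, choose one, $p$, for which the largest modulus of a root is smallest. Let $\lambda$ be a root of $p$ of that modulus. Then $|\lambda|>1$, because $L$ is hyperbolic and $p(0)=\pm1$. A nonzero rational vector in $\ker p(L)$ generates a proper rational invariant subspace $W$ with characteristic polynomial $p$. Take a $\lambda$-eigenvector $w\in W\otimes\C$ and a nonzero $k\in\Z^d$ with $k\cdot W=0$. Let $k_j=(L^{\top})^jk$, and define
$$
\varphi(x)=\mathrm{Re}\,(e^{2\pi ik\cdot x}w),\qquad
\psi(x)=\sum_{j\ge0}\mathrm{Re}\,(\lambda^{-j-1}e^{2\pi ik_j\cdot x}w).
$$
Both functions take values in $W$ and are constant along $W$, and $L\psi-\psi\circ L=\varphi$.

Let $f=L+t\varphi$ with $t\ne0$ small. The derivative $Df$ acts as $L$ on both $W$ and $\R^d/W$. So $f$ preserves $m$ and has the exponents of $L$. The homeomorphism $\Id+t\psi$, whose inverse is $\Id-t\psi$, conjugates $f$ to $L$.

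The frequencies $\pm k_j$ are distinct. The minimal polynomial of $k$ under $L^\top$ is rational, so it has a root of modulus at least $|\lambda|$. Hence $|\lambda|^{-j}|k_j|\not\to0$, and $\psi$ is not $C^1$ by the Riemann--Lebesgue lemma. Any other conjugacy differs from this one by an affine map \cite{Wal}. This proves (a).

\subsection{A family of Anosov diffeomorphisms of $\T^3$}
Let $n$ be a large integer. Below, $C$ denotes absolute constants and $C_n$ denotes constants depending only on $n$. The matrix
$$
L=\begin{pmatrix}n&1&0\\0&n&1\\1&0&0\end{pmatrix}
$$
has the irreducible characteristic polynomial $z(z-n)^2-1$. Its roots satisfy $0<\kappa<(n-1)^{-2}$ and $n-1<\rho_1<n<\rho_2<n+1$. The functional $\xi(x)=x_3-\sqrt\kappa\,x_1+\kappa x_2$ satisfies $\xi\circ L=\kappa\xi$. Its kernel is the unstable plane $V$, with basis $b_1=(1,0,\sqrt\kappa)$, $b_2=(0,1,-\kappa)$. In this basis $L|_V$ has the positive matrix
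$$
B=\begin{pmatrix}n&1\\ \sqrt\kappa&n-\kappa\end{pmatrix}=n\big(\Id+O(1/n)\big).
$$
For $0\le t\le8$ let $f_t=L\circ\tau_t\circ\sigma_t$, where
$$
\sigma_t(x)=x+\tfrac t{2\pi}\sin(2\pi x_2)\,b_1,\qquad
\tau_t(x)=x+\tfrac t{2\pi}\sin(2\pi x_1)\,b_2 .
$$
These shears are analytic diffeomorphisms preserving $m$. We have $\xi\circ f_t=\kappa\xi$ and $D_xf_t|_V=BM_t(x)$, where
$$
M_t(x)=\begin{pmatrix}1&0\\t\cos2\pi x_1'&1\end{pmatrix}
\begin{pmatrix}1&t\cos2\pi x_2\\0&1\end{pmatrix},\qquad x_1'=x_1+\tfrac t{2\pi}\sin2\pi x_2 .
$$
So $f_t^{-1}$ contracts the planes parallel to $V$ by a factor $\theta=C/n$, with $\kappa\le\theta<1$, while $Df_t$ contracts $\R^3/V$. Thus every $f_t$ is Anosov.

The exponents of $(f_t,m)$ are $\log\kappa$ and two positive numbers with sum $\log\rho_1\rho_2$. Let $\chi(t)$ be the top one. Then $f_t$ has the exponents of $L$ exactly when $\chi(t)=\log\rho_2$.

For $t>0$ the map $f_t$ is not $C^1$ conjugate to $L$. Indeed, $0$ is a fixed point, $M_t(0)=\left(\begin{smallmatrix}1&t\\t&1+t^2\end{smallmatrix}\right)$, and $B$ is positive, so $\operatorname{tr}D_0f_t>\operatorname{tr}L$. Therefore (b) follows from the next lemma and the intermediate value theorem.

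\begin{lemma}\label{chi}
For large $n$:
\begin{enumerate}
\item $\chi(t)\le\log\rho_2$ for all small $t>0$;
\item $\chi(8)>\log\rho_2$;
\item $\chi$ is continuous on $[0,8]$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Lemma \ref{chi}}
(1) For small $t$ the matrices $BM_t(x)$ are positive, and hence so are $D_xf_t^j|_V$. Since $f^j_t-L^j$ is periodic, $\int D_xf^j_t|_V\,dm=B^j$. Use as a norm the sum of the absolute values of the entries. Jensen's inequality gives $\int\log\|D_xf^j_t|_V\|\,dm\le\log\|B^j\|$. Dividing by $j$ and letting $j\to\infty$ proves (1).

\vskip.1cm
(2) Write $f=f_8$ and $M=M_8$, and use the maximum norm in the basis $b_1,b_2$. For a line $\zeta=\R v$ in $V$, put $\phi(x,\zeta)=\log(|M(x)v|/|v|)$. This is a $C$-Lipschitz function of $(x_1,x_2,\zeta)$ alone. The components of $M(x)v$ are
$$
w_1=v_1+8v_2\cos2\pi x_2,\qquad w_2=v_2+8w_1\cos2\pi x_1' .
$$
The change of variables $(x_1,x_2)\mapsto(x_1',x_2)$ preserves area on $\T^2$. By Jensen's formula, for real $a,b$,
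$$
\int_0^1\log|a+b\cos2\pi s|\,ds\ge\log\big(\tfrac12\max\{|a|,|b|\}\big).
$$
Integrating first in $x_1'$ and then in $x_2$, we get $\iint\log|w_2|\ge\int\log(4|w_1|)\ge\log(2|v|)$. Thus
\begin{equation}\label{expand}
\int_{\T^2}\phi(x,\zeta)\,dx_1dx_2\ge\log2\quad\text{for every line }\zeta .
\end{equation}

Take a constant line field $\zeta_0=\R v$ with $|v|=1$, and define $\zeta_{j+1}(fx)=BM(x)\zeta_j(x)$. The Lipschitz constants $K_j$ of $\zeta_j$ along $V$ satisfy $K_0=0$ and $K_{j+1}\le C\theta(1+K_j)$. So $K_j\le C/n$ for all $j$. Let $Q=[0,1]b_1+[0,1]b_2$, with normalized area. For every $x$, the first two coordinates are uniformly distributed in $\T^2$ on $x+Q$. By translation invariance of $m$ and \eqref{expand},
\begin{align*}
\int\phi(x,\zeta_j(x))\,dm&=\int\!\!\int_Q\phi(x+y,\zeta_j(x+y))\,dy\,dm\\
&\ge\int\!\!\int_Q\phi(x+y,\zeta_j(x))\,dy\,dm-\frac Cn\ \ge\ \log2-\frac Cn .
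\end{align*}
Summing over $j<J$ and using $B=n(\Id+O(1/n))$ and invariance of $m$, we obtain $\int\log|D_xf^Jv|\,dm\ge J(\log2n-C/n)$. Hence
$$
\chi(8)\ge\log2n-C/n>\log(n+1)>\log\rho_2 .
$$

(3) We use the theorem of Backes, Brown and Butler \cite[Theorem 1.1]{BBB}. Consider a subshift of finite type with a fully supported ergodic measure that has local product structure. The theorem says that the Lyapunov exponents are continuous, in the H\"older topology, on the set of fiber bunched H\"older $GL(2,\R)$ cocycles.

By structural stability there are conjugacies $h_t\circ L=f_t\circ h_t$, continuous in $t$, with $h_0=\Id$. By Pesin's formula, $m$ has maximal entropy for $f_t$, so $(h_t)_*m=m$. Let $\varpi:\Sigma\to\T^3$ be the coding given by a fine Markov partition for $L$. Then $\chi(t)$ is the top exponent of the cocycle $\mathcal A_t=BM_t\circ h_t\circ\varpi$ with respect to the Parry measure. Give $\Sigma$ the metric $\theta^{j}$, where $j$ is the least $|i|$ for which the $i$-th symbols differ.

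Suppose that $\omega$ and $\omega'$ agree for $|i|\le j$. Since $h_t-\Id$ is uniformly bounded, the points $h_t\varpi\omega$ and $h_t\varpi\omega'$ have lifts $p,p'$ with
$$
d_i:=|f^i_tp-f^i_tp'|\le C_n\quad\text{for } |i|\le j .
$$
From $\xi\circ f_t=\kappa\xi$ we get $|\xi(f^i_tp-f^i_tp')|\le C_n\kappa^j$ for $i\ge0$. Contraction of $f_t^{-1}$ along $V$ then gives $d_i\le\theta d_{i+1}+C_n\kappa^j$ for $0\le i<j$, and hence $d_0\le C_n\theta^j$.

So the cocycles $\mathcal A_t$ are uniformly Lipschitz. They are continuous in $t$ in the $C^0$ norm, and therefore in the $\frac12$-H\"older norm. They are fiber bunched, because
$$
\|\mathcal A_t\|\,\|\mathcal A_t^{-1}\|\,\theta^{1/2}\le Cn^{-1/2}<1 .
$$
The cited theorem gives (3). This completes the proof of Theorem \ref{sharp}. \qed

\section{Proof of Theorem \ref{partial}}

The topological conjugacy is obtained as in \cite[Section 4]{GKS18}, from the two results below. They apply to volume-preserving perturbations, small in the topology of the theorem, of any totally irreducible $L$ with two-dimensional center. Recall that $f$ is \emph{accessible} if every two points are joined by a path made of finitely many arcs in stable and unstable leaves.
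\begin{itemize}
\item If $f$ is accessible, then its two center exponents are different \cite[Theorem 8.1]{AV}.
\item If $f$ is not accessible, then $h\circ L=f\circ h$ for a homeomorphism $h$ that is uniformly $\CH$ along the center subspace of $L$ \cite[Section 6]{RH}; see also \cite[Remark 8.3]{AV}.
\end{itemize}
In our case both center exponents vanish, so such an $h$ exists. Its linear part commutes with $L$. Composing with the inverse of the linear part, we may assume that $h$ is homotopic to the identity.

We are now in the setting of Section \ref{setting}. The argument of Section \ref{outline} shows that $h_*m$ is the invariant volume, and that $h$ is regular along every stable and unstable block. Together with smoothness along the center, Lemma \ref{journe} shows that $h$ is $\CH$. Since $h_*m$ has bounded density, the Jacobian of $h$ is bounded away from zero, so $h$ is a diffeomorphism. If $f$ is $C^\infty$, then so is $h$, by \cite[Theorem 1.1]{KSW}. \qed

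\end{document}
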